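\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\Cous}{Cous}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

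\begin{document}

\title{Witt-rational singularities in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that splinters and BCM-rational singularities of finite type over a mixed characteristic discrete valuation ring are Witt-rational, in every dimension and every residue characteristic. The same holds for Cohen--Macaulay klt singularities that admit a resolution. In particular, each fibre of a resolution has $1$ modulo $q$ points over $\F_q$. We also extend the congruence of Berthelot, Esnault and R\"ulling from regular models to models with splinter or BCM-rational singularities. The proofs combine the annihilation of cohomology by finite covers with $p$-adic Hodge theory.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi:Y\to X$ be a proper birational morphism, and let $x$ be a point of $X$ with values in a finite field $\F_q$. How many $\F_q$-points of $Y$ lie above $x$? Nothing can be said in general, since the fibre may be an elliptic curve. If the singularities are rational in a suitable sense, however, one expects the answer to be $1$ modulo $q$. The cohomological form of this expectation is that the higher direct images of the Witt vector sheaves are killed by a fixed power of $p$. Singularities with this property are called \emph{Witt-rational}. The problem of showing that the usual substitutes for rational singularities have it goes back to Blickle--Esnault \cite{BE} and Chatzistamatiou--R\"ulling \cite{CR12}, who worked over a field of characteristic $p$. We solve the mixed characteristic form of this problem.

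Let $R$ be an excellent discrete valuation ring whose fraction field $K$ has characteristic $0$ and whose residue field $k$ has characteristic $p>0$. A \emph{model} is an integral, separated, flat $R$-scheme of finite type. A normal model $X$ is \emph{$+$-rational} if each local ring $(S,\fm)$ of $X$ at a point of $X_k$ is Cohen--Macaulay and the map
\[ H^{\dim S}_\fm(S)\to H^{\dim S}_\fm(S^+) \]
is injective, where $S^+$ is an absolute integral closure. This is the counterpart of $F$-rationality. It holds if these local rings are BCM-rational in the sense of Ma--Schwede \cite{MS}, or if they are splinters (see \cite{BhaCM}). In particular, it holds for regular models by Andr\'e's direct summand theorem \cite{And}. We prove the following two theorems.

\begin{theorem}\label{thm:main}
Let $\pi:Y\to X$ be a proper birational morphism of models. Assume that either
\begin{enumerate}
\item[(a)] $X$ and $Y$ are $+$-rational, or
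\item[(b)] $X$ is Cohen--Macaulay and of klt type, $Y$ is regular, and $\pi$ is projective.
\end{enumerate}
Then there is an integer $N$ such that
\[ p^N\cdot \R^i\pi_*W_n\cO_{Y_k}=0\qquad\text{for all } i,n\geq 1. \]
If $k$ is perfect, then $H^i(\pi^{-1}(x),W\cO)\otimes\Q=0$ for all closed points $x\in X_k$ and all $i>0$. If $k$ is finite and $\F_q\supset k$, then the number of points of $Y(\F_q)$ above any point of $X(\F_q)$ is $1$ modulo $q$.
\end{theorem}

\begin{theorem}\label{thm:global}
Assume that $R$ is complete and $k$ is perfect, and let $X$ be a proper $+$-rational model.
\begin{enumerate}
\item If $H^i(X_K,\cO)=0$ for some $i$, then $H^i(X_k,W\cO)\otimes\Q=0$.
\item If $k$ is finite, $X_K$ is geometrically connected, and $H^i(X_K,\cO)=0$ for all $i>0$, then $|X(\F_q)|\equiv1\bmod q$ for all $\F_q\supset k$.
\item If $k$ is finite and $X'$ is a proper $+$-rational model birational to $X$ over $R$, then $|X(\F_q)|\equiv|X'(\F_q)|\bmod q$ for all $\F_q\supset k$.
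\end{enumerate}
\end{theorem}

The conclusions of Theorem \ref{thm:main} also hold when $X$ is $+$-rational and $Y$ is the quotient of a regular Galois alteration of $X$ by its group. Such a $Y$ always exists, so no resolution of singularities is needed; see \S\ref{sec:birational}.

When $X$ and $Y$ are both regular, Chatzistamatiou--R\"ulling \cite{CR15} proved the stronger statement that the higher direct images of $\cO_Y$ vanish. That vanishing is also known for klt threefolds with $p>5$ \cite{BK} and for Cohen--Macaulay threefolds of klt type \cite{BKR}. For singular $X$ of arbitrary dimension, the closest earlier results concern varieties over a perfect field of characteristic $p$. There Baudin \cite{Bau} showed that $F$-rational singularities are $\Q_p$-rational, which is the slope $0$ part of Witt-rationality, and that they are Witt-rational in dimension $3$. Baudin--Kawakami--R\"osler \cite{BKR} proved $\Q_p$-rationality in the Cohen--Macaulay klt case. For regular models, parts (1) and (2) of Theorem \ref{thm:global} are the main results of Berthelot--Esnault--R\"ulling \cite{BER}. Esnault--Xu \cite{EX} showed that the congruence fails for arbitrary singular models.

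\subsubsection*{An informal outline of the proofs}
By theorems of Bhatt, the cohomology of $\pi$ modulo $p$ dies on finite covers, and so does the lower local cohomology of $X$. We deduce that, for $+$-rational $X$, the Witt vector cohomology of $X$ splits off from that of $Y$. Classes in the complement that are supported at a closed point then lift to $p$-power torsion classes in the cohomology of the \emph{mixed characteristic} sheaves $W_n\cO_Y$. On a proper semistable model such a class has vanishing ghost components, and weak admissibility forces its reduction to have bounded order. An argument with unipotent group schemes carries this bound over to imperfect residue fields. This lets us treat non-closed points by enlarging $R$, and we finish by induction on the relative dimension.

\subsubsection*{Notation and conventions}
We write $\varpi$ for a uniformiser of $R$. For a model $X$, we let $X_0$ be the closed subscheme defined by $p=0$, and we put $d_x=\dim\cO_{X,x}$. Local cohomology $H^i_x$ is computed on $\Spec\cO_{X,x}$. The Frobenius and Verschiebung of Witt vectors are $F$ and $V$, and $w_j(a)=\sum_{l\leq j}p^la_l^{p^{j-l}}$ is the $j$-th ghost component. As an abelian sheaf, $W_n\cO$ has a $V$-adic filtration with $n$ graded pieces, each isomorphic to $\cO$.

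A family of abelian groups or sheaves, indexed by $n$ and perhaps by other parameters, is \emph{bounded} if a single power of $p$ kills all of its members. A family of complexes lying in a fixed range of degrees is bounded if its cohomology is. Boundedness passes to subquotients, extensions and cones. It is also preserved by direct images and local cohomology on finite-dimensional noetherian spaces.

We use two standard facts about a proper scheme $Z$ over a perfect field $k$. First, $H^i(Z,W\cO)=\lim_nH^i(Z,W_n\cO)$, the torsion in this group is killed by a power of $p$, and the quotient by the torsion is finite free over $W(k)$ (see \cite{Ser} and \cite[\S2]{BBE}). Second, if $k$ is finite, $Z$ is geometrically connected, and $H^i(Z,W\cO)\otimes\Q=0$ for $i>0$, then $|Z(\F_q)|\equiv1\bmod q$ for all $\F_q\supset k$ (see \cite[Corollary 1.3 and Proposition 6.3]{BBE}).

\subsubsection*{Organisation of the paper}
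The splitting is constructed in \S\ref{sec:split}. Torsion classes on semistable models are treated in \S\ref{sec:semistable}, and imperfect fields in \S\ref{sec:imperfect}. We prove Theorem \ref{thm:main} in \S\ref{sec:birational} and Theorem \ref{thm:global} in \S\ref{sec:points}. The examples in \S\ref{sec:examples} illustrate the hypotheses.

\section{A consequence of two theorems of Bhatt}
\label{sec:split}

This section shows that the Witt vector cohomology of a $+$-rational model splits off from that of any modification. We start with two elementary properties of Witt vectors. The second is a case of Zink's logarithmic coordinates (see \cite[\S1.4]{Zin02}).

\begin{lemma}\label{lem:witt}
\begin{enumerate}
\item For a model $X$, the kernel of $W_n\cO_{X_0}\to W_n\cO_{X_k}$ is bounded.
\item For a $p$-torsion-free ring $A$, the map $(p^{-j-1}w_j)_{0\leq j<n}:W_n(pA)\to A^{\oplus n}$ is an isomorphism of groups, natural in $A$.
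\end{enumerate}
\end{lemma}
\begin{proof}
In characteristic $p$ we have $p^m=V^mF^m$, and $F^m$ kills the kernel in (1) once $\varpi^{p^m}\in pR$. For (2), note that $p^{-j}w_j(a)=a_j+\sum_{l<j}p^{-(j-l)}a_l^{p^{j-l}}$. Each term lies in $pA$ because $p^m\geq m+1$. The map is therefore defined, and it is bijective because the formula is triangular.
\end{proof}

The technique of annihilating cohomology classes by finite covers is due to Hochster--Huneke \cite{HH}, and a cohomological treatment is given in \cite{BhaGS}. We need it in the following mixed characteristic form.

\begin{theorem}[{Bhatt, \cite[Theorems 1.1 and 1.11]{BhaCM}}]\label{thm:bhatt}
Let $(S,\fm)$ be an excellent normal local domain of mixed characteristic $(0,p)$.
\begin{enumerate}
\item $H^i_\fm(S^+/p)=0$ for $i<\dim S-1$.
\item Let $Y\to\Spec S$ be proper and birational with $Y$ integral, and let $Y^+$ be the normalisation of $Y$ in the fraction field of $S^+$. Then $S^+/p\to\R\Gamma(Y^+,\cO/p)$ is a quasi-isomorphism.
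\end{enumerate}
\end{theorem}

For a proper birational morphism $\pi:Y\to X$ of models, we define complexes on $X$ by the triangles
\[ W_n\cO_X\to\R\pi_*W_n\cO_Y\to C_n(\pi)\qquad\text{and}\qquad W_n\cO_{X_0}\to\R\pi_*W_n\cO_{Y_0}\to\ol C_n(\pi). \]
Our hypotheses on singularities enter through a Witt vector version of pseudo-rationality.

\begin{definition}
The morphism $\pi$ is \emph{admissible} if $X$ is normal and, for all $x\in X_0$ and $n\geq1$, the ring $\cO_{X,x}$ is Cohen--Macaulay and the map $H^{d_x}_x(W_n\cO_X)\to H^{d_x}_x(\R\pi_*W_n\cO_Y)$ is injective.
\end{definition}

\begin{proposition}\label{prop:admissible}
A proper birational morphism $\pi:Y\to X$ of models is admissible if $X$ is $+$-rational. It is also admissible in case \textup{(b)} of Theorem \ref{thm:main}.
\end{proposition}
\begin{proof}
Fix $x\in X_0$, write $(S,\fm)$ for its local ring and $d=d_x$, and base change to $S$.

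Assume first that $X$ is $+$-rational. By Theorem \ref{thm:bhatt}(2), $p$ acts invertibly on the cone of $S^+\to\R\Gamma(Y^+,\cO)$, so this cone has no local cohomology at $\fm$. The $V$-adic filtration then shows that $W_n\cO$ has the same cohomology with supports over $\fm$ on $\Spec S^+$ as on $Y^+$. Since $Y^+\to\Spec S$ factors through $Y$, it is enough to show that $H^d_\fm(W_nS)\to H^d_\fm(W_nS^+)$ is injective.

By Theorem \ref{thm:bhatt}(1), $p$ acts injectively on the $p$-power torsion module $H^{d-1}_\fm(S^+)$, so this module is zero. Hence the sequence
\[ 0\to H^d_\fm(W_{n-1}T)\xrightarrow{V}H^d_\fm(W_nT)\to H^d_\fm(T) \]
is exact for both $T=S$ and $T=S^+$. Injectivity follows by induction on $n$, the case $n=1$ being the hypothesis.

In case (b) we have $\pi_*\omega_Y=\omega_X$, because the discrepancies of a klt pair exceed $-1$. We also have $\R^1\pi_*\omega_Y=0$: the main theorem of \cite{BKR} asserts this for any resolution of a Cohen--Macaulay scheme of klt type. By duality, $H^d_x(\cO_X)\to H^d_x(\R\pi_*\cO_Y)$ is injective and $H^{d-1}_x(\R\pi_*\cO_Y)=0$. The same induction on $n$ now applies, with $Y$ in place of $S^+$.
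\end{proof}

Next, we pass from local cohomology to complexes of sheaves.

\begin{proposition}\label{prop:split}
Let $\pi:Y\to X$ be admissible.
\begin{enumerate}
\item For all $x\in X_0$ and all $i,n$, the map $H^i_x(\R\pi_*W_n\cO_Y)\to H^i_x(C_n(\pi))$ is surjective.
\item The map $W_n\cO_{X_0}\to\R\pi_*W_n\cO_{Y_0}$ has a left inverse in the derived category of abelian sheaves.
\item Assume that $Y_K$ has rational singularities. After replacing $X$ by an open neighbourhood of $X_0$, the variety $X_K$ has rational singularities and the cone of $C_n(\pi)\to\ol C_n(\pi)$ is bounded.
\end{enumerate}
\end{proposition}
\begin{proof}
The complex $\R\Gamma_x(W_n\cO_X)$ is concentrated in degree $d_x$. By admissibility, its map to $\R\Gamma_x(\R\pi_*W_n\cO_Y)$ is injective on all cohomology groups. This gives (1).

For (2), the idea is that $X$ and $Y$ give rise to the same Cousin complex. Let $\cF$ denote either $W_n\cO$ or $W_n(p\cO)\cong\cO^{\oplus n}$. For $j\geq1$, the sheaf $\R^j\pi_*\cO_Y$ is supported in codimension at least $j+1$, so $H^m_x(C_1(\pi))=0$ for $m\geq d_x$. The cone of $\cF_X\to\R\pi_*\cF_Y$ is an iterated extension of copies of $C_1(\pi)$. Together with admissibility, this gives, for $x\in X_0$,
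\begin{equation}\label{eq:cousin}
H^m_x(\R\pi_*\cF_Y)=0\ \text{ for } m>d_x,\qquad H^{d_x}_x(\cF_X)\xrightarrow{\ \sim\ }H^{d_x}_x(\R\pi_*\cF_Y).
\end{equation}

Represent $\cF_X$ and $\R\pi_*\cF_Y$ by complexes of flasque sheaves, using Godement resolutions. In either case, let $M$ be the subcomplex of sections supported on $X_0$. Let $\Fil^rM$ consist of the sections supported on $\{x\in X_0:d_x\geq r\}$. Then $\cH^m(\gr^rM)$ is the direct sum of the skyscraper sheaves $H^m_x(M)$, over the points $x\in X_0$ with $d_x=r$ (see \cite[Chapter IV, \S\S1--2]{Har}). Define complexes by
\[ \Cous(M)^r=\cH^r(\gr^rM),\qquad \Dec(M)^r=\{s\in\Fil^rM^r: ds\in\Fil^{r+1}M^{r+1}\}. \]
There are maps of complexes, functorial in the filtered complex $M$,
\[ M\leftarrow\Dec(M)\to\Cous(M). \]
By Deligne's d\'ecalage (see \cite[1.3.3--1.3.4]{Del}), the left map is a quasi-isomorphism if $\cH^m(\gr^rM)=0$ for $m>r$, and the right map is one if $\cH^m(\gr^rM)=0$ for $m<r$.

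Thus both maps are quasi-isomorphisms for $\cF_X$. By \eqref{eq:cousin}, the left map is one for $\R\pi_*\cF_Y$, and pullback identifies the two Cousin complexes. This produces a zigzag that is left inverse to pullback. The zigzag commutes with the inclusion $W_n(p\cO)\to W_n\cO$ at the level of complexes, so we may pass to cones. The quotient $W_n(\cO/p)$ is already supported on the special fibre, and (2) follows.

For (3), admissibility for $n=1$ and local duality show that $\pi_*\omega_Y\to\omega_X$ is surjective along $X_0$. Shrink $X$ so that this map is surjective and $X$ is Cohen--Macaulay. As $Y_K$ has rational singularities, Kempf's criterion (see \cite[p.~50]{KKMS}) shows that $X_K$ has them too. Hence $C_1(\pi)$ vanishes on $X_K$, and its cohomology is killed by a power of $p$. By Lemma \ref{lem:witt}(2), the cone in question is $C_1(\pi)^{\oplus n}[1]$.
\end{proof}

For regular $X$ and $Y$, the following corollary is essentially the injectivity theorem \cite[Theorem 1.5]{BER}, proved there with the relative de Rham--Witt complex.

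\begin{corollary}\label{cor:inj}
Let $f:Y\to X$ be a proper, surjective, generically finite morphism of models, with $X$ $+$-rational. Then the kernel of $H^i(X_0,W_n\cO)\to H^i(Y_0,W_n\cO)$ is bounded.
\end{corollary}
\begin{proof}
We may replace $Y$ by an alteration. Using Chow's lemma and a Galois closure, we may assume that $f$ is projective and that a finite group $G$ acts on $Y$ over $X$, with $Y/G\to X$ birational. For a $p$-torsion-free ring $B$ with a $G$-action, $\sum_{g\in G}g$ maps $W_n(B)$ to $W_n(B^G)$ and $W_n(pB)$ to $W_n(pB^G)$. It therefore induces a trace
\begin{equation}\label{eq:trace}
W_n(B/p)\to W_n(B^G/p),
\end{equation}
whose composite with pullback is multiplication by $|G|$. Now apply Propositions \ref{prop:admissible} and \ref{prop:split}(2) to $Y/G\to X$.
\end{proof}

\section{The bound for semistable models}
\label{sec:semistable}

In this section $R$ is complete, $k$ is perfect, $K_0=W(k)[1/p]$, and $Y$ is a proper semistable model with its usual log structure. We fix a degree $i$ and prove the following.

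\begin{proposition}\label{prop:semistable}
The map $H^i(Y,W_n\cO)\to H^i(Y_k,W_n\cO)$ has bounded cokernel, and the image of the torsion subgroup of $H^i(Y,W_n\cO)$ is bounded.
\end{proposition}

The proof refines the weak admissibility argument of \cite[Theorem 2.1]{BER}. We first list what we need from $p$-adic Hodge theory. Let $D=H^i_\crys(Y_k/W(k))\otimes\Q$ be the log crystalline cohomology, with its Frobenius $\varphi$. Let $D^{<1}$ be the part with slopes less than $1$. Let $P$ be the $p$-adically completed divided power envelope of $W(k)[u]\to R/p$, $u\mapsto\varpi$. It has the log structure given by $u$ and the Frobenius lift $u\mapsto u^p$. Put $H=\lim_mH^i_\crys(Y_0/(P/p^m))$.

\begin{enumerate}
\item[(i)] Evaluation on the thickenings $W_n(Y_k)$ gives a Frobenius-equivariant map $D\to H^i(Y_k,W\cO)\otimes\Q$, which restricts to an isomorphism on $D^{<1}$ (see \cite[Theorem 4.19]{HK} and the proof of \cite[Theorem 2.1]{BER}).
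\item[(ii)] The map $H\otimes\Q\to D$ given by $u\mapsto0$ has a $K_0$-linear, $\varphi$-equivariant section $s$. The composite of $s$ with the map $H\otimes\Q\to H^i_{\mathrm{dR}}(Y_K)$ given by $u\mapsto\varpi$ induces the Hyodo--Kato isomorphism $D\otimes_{K_0}K\cong H^i_{\mathrm{dR}}(Y_K)$ (see \cite[\S5]{HK} and \cite[\S4.4]{Tsu}).
\item[(iii)] With its monodromy operator and the resulting Hodge filtration, $D$ is weakly admissible. This is a consequence of \cite[Theorem 0.2]{Tsu}.
\end{enumerate}

Let $\lambda:D^{<1}\to H^i(Y_K,\cO)$ be the Hyodo--Kato map followed by the projection modulo $\Fil^1$. Fix norms on these two finite-dimensional $K_0$-vector spaces.

\begin{lemma}\label{lem:norm}
There are an integer $r$ and a constant $c$ such that $\|y\|\leq c\max_{0\leq j<r}\|\lambda\varphi^jy\|$ for all $y\in D^{<1}$.
\end{lemma}
\begin{proof}
The subspace $D'=\bigcap_{j\geq0}\ker(\lambda\varphi^j)$ is stable under $\varphi$. The monodromy operator lowers slopes by $1$, and the slopes of $D$ are non-negative, so it kills $D'$. Since $D'\otimes K\subset\Fil^1$, the Hodge number of $D'$ is at least $\dim D'$. If $D'\neq0$, its Newton number is less than $\dim D'$, which contradicts (iii). Thus $D'=0$, and $(\lambda\varphi^j)_{0\leq j<r}$ is injective for some $r$. This map is $K_0$-linear once the scalars on the $j$-th factor are twisted by the $j$-th power of Frobenius. An injective linear map of finite-dimensional spaces is bounded below.
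\end{proof}

We now lift classes from the special fibre by evaluating crystalline cohomology on Witt vectors, as is done in the theory of displays \cite{Zin02}.

\begin{lemma}\label{lem:lift}
There are a lattice $\Lambda\subset D^{<1}$ and additive maps $\theta_n:\Lambda\to H^i(Y,W_n\cO)$, compatible as $n$ varies, such that:
\begin{enumerate}
\item $w_j\theta_n(x)=\lambda\varphi^j(x)$ in $H^i(Y_K,\cO)$ for $0\leq j<n$;
\item the induced map $\ol\theta:\Lambda\to H^i(Y_k,W\cO)$ becomes the isomorphism in \textup{(i)} after tensoring with $\Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sheaf $W_n\cO_Y$ is $p$-torsion-free. The kernel of $W_n\cO_Y\to\cO_{Y_0}$ is generated by $p$ and the image of $V$, and it has divided powers because $(Va)^m=p^{m-1}V(a^m)$. Give $W_n\cO_Y$ the Teichm\"uller lift of the log structure of $Y$. There is a canonical map $W(k)\to W_n(R)$ whose ghost components are the powers of Frobenius. Together with $u\mapsto[\varpi]$, it defines a map $P\to W_n(R)$. In this way $W_n\cO_Y/p^m$ is a log divided power thickening of $Y_0$ over $P/p^m$, and evaluation gives maps
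\[ \psi_n:H\to\lim_mH^i(Y,W_n\cO_Y/p^m)=H^i(Y,W_n\cO). \]
The equality holds because the groups $H^*(Y,W_n\cO)$ are finite $W(k)$-modules.

The ghost map $w_j:W_n\cO_Y\to\cO_Y$ lifts the $j$-th power of the absolute Frobenius of the log scheme $Y_0$, and it is compatible with the $j$-th power of the Frobenius of $P$. By functoriality, $w_j\psi_n=\psi_1\varphi^j$. Here $\psi_1$ is specialisation to de Rham cohomology followed by projection to $H^i(Y,\cO)$. Likewise, $W_n\cO_Y\to W_n\cO_{Y_k}$ is a map of thickenings over $P\to W(k)$, so $\psi_n$ reduces to the evaluation map in (i).

Choose $\Lambda$ so small that $s|_\Lambda$ lifts to a linear map $\tilde s:\Lambda\to H$, and put $\theta_n=\psi_n\tilde s$. Both assertions follow from (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:semistable}]
Let $\ol\theta_n:\Lambda\to H^i(Y_k,W_n\cO)$ be the reduction of $\theta_n$. The cokernel of $\ol\theta$ is killed by a power of $p$. The cokernel of $H^i(Y_k,W\cO)\to H^i(Y_k,W_n\cO)$ is the kernel of $V^n$ on $H^{i+1}(Y_k,W\cO)$, which consists of torsion elements and so is bounded. Hence some $p^a$ kills the cokernel of every $\ol\theta_n$. This proves the first assertion.

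Let $\tau\in H^i(Y,W_n\cO)$ be a torsion class with reduction $\ol\tau$, and write $p^a\ol\tau=\ol\theta_n(x)$ with $x\in\Lambda$. All constants below are independent of $n$ and $\tau$. The class $\theta_n(x)-p^a\tau$ comes from $H^i(Y,W_n(\varpi\cO))$. The map $w_j$ sends $W_n(\varpi\cO)$ into the ideal generated by the elements $p^l\varpi^{p^{j-l}}$ for $0\leq l\leq j$. These have absolute value at most a constant times $|p|^j$. Since $w_j(\tau)$ vanishes in $H^i(Y_K,\cO)$, Lemma \ref{lem:lift}(1) gives a constant $c'$ with
\[ \|\lambda\varphi^jx\|\leq c'|p|^j\qquad\text{for } 0\leq j<n. \]
As $p^n\ol\tau=0$, we may assume that $n\geq r$. Applying Lemma \ref{lem:norm} to $y=\varphi^{n-r}x$, we find a constant $b\geq0$ such that $\varphi^nx=p^{n-b}x'$ with $x'\in\Lambda$.

On $H^i(Y_k,W\cO)\otimes\Q$ we have $V=p\varphi^{-1}$, so $p^b\ol\theta(x)-V^n\ol\theta(x')$ is torsion. Let $p^e$ kill the torsion of $H^i(Y_k,W\cO)$. Reducing modulo $V^n$ gives $p^{b+e}\ol\theta_n(x)=0$, and therefore $p^{a+b+e}\ol\tau=0$.
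\end{proof}

\section{The bound for imperfect fields}
\label{sec:imperfect}

Our induction will produce imperfect residue fields, and an inseparable field extension can kill classes in Witt vector cohomology. This section bounds the order of such classes. Let $k$ be any field of characteristic $p$, with algebraic closure $\ol k$, and let $Z$ be a proper $k$-scheme.

\begin{proposition}\label{prop:imperfect}
The kernel of $H^i(Z,W_n\cO)\to H^i(Z_{\ol k},W_n\cO)$ is bounded.
\end{proposition}

We control this kernel by the flat cohomology of certain group schemes, which are finite level relatives of the formal groups of Artin--Mazur \cite{AM}. Fix a finite affine open cover of $Z$. For a $k$-algebra $A$, let $\cK_n(A)$ be the \v Cech complex of $W_n\cO$ on $Z_A$. Then $\cK_n$ is a complex of fppf sheaves. Each graded piece of its $V$-adic filtration is a complex of quasi-coherent sheaves, quasi-isomorphic to $\bigoplus_jH^j(Z,\cO)\otimes_k\mathbf{G}_a[-j]$. Consequently
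\begin{equation}\label{eq:fppf}
\R\Gamma_{\mathrm{fppf}}(\Spec k,\cK_n)=\R\Gamma(Z,W_n\cO),
\end{equation}
and the cohomology sheaves $\cH^j_n$ of $\cK_n$ are commutative affine group schemes of finite type over $k$. Here we use that such group schemes are closed under kernels, cokernels and extensions of fppf sheaves.

\begin{lemma}\label{lem:smooth}
There is an integer $N$ such that the image $p^N\cH^j_n$ is smooth for all $j$ and $n$.
\end{lemma}
\begin{proof}
We may assume that $k=\ol k$. We first compare $\cH^j_n$ with a smooth group, and then remove the infinitesimal error.

Let $\bD=W(k)[F,V]$ be the Dieudonn\'e ring. For a $k$-algebra $A$, let $E_A\supset\bD$ be the $p$-typical Cartier ring (see \cite[Kapitel IV]{Zin84}). Its elements have unique expansions $\sum V^l[a_{lm}]F^m$, with finitely many terms for each $l$, and it acts on $W(B)$ for every $A$-algebra $B$. For a complex $M$ of left $\bD$-modules, let $\Phi_n(M)$ be the complex of fppf sheaves associated with
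\[ A\mapsto(E_A/V^nE_A)\otimes^{\mathrm L}_{\bD}M. \]
The right $\bD$-module $E_A/V^nE_A$ has a filtration with graded pieces $E_A/VE_A=A\otimes_k\bD/V\bD$. Hence $\Phi_n(M)$ has a filtration with graded pieces $\mathbf{G}_a\otimes_k\mathrm{cone}(V:M\to M)$. Now take $M$ to be the \v Cech complex of $W\cO_Z$. The action of $E_A$ defines a map $\Phi_n(M)\to\cK_n$. It is a quasi-isomorphism, since it is one on graded pieces.

Let $L^j$ be the quotient of $H^j(Z,W\cO)$ by its torsion. The ring $\bD$ is noetherian, and $\bD[1/p]$ is a skew Laurent polynomial ring over a field, so it has global dimension $1$. Thus $\mathrm{Ext}^m_\bD(L^j,L^{j'})\otimes\Q=0$ for $m\geq2$. The torsion in $H^*(M)$ is killed by a power of $p$. It follows that there are maps in both directions between $M$ and $\bigoplus_jL^j[-j]$, in the derived category of $\bD$-modules, whose composites are multiplication by some $p^a$.

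Fix $j$. As $V$ is injective on $L^j$, the complex $\cG_n=\Phi_n(L^j)$ is a single sheaf, and it is an iterated extension of vector groups. It is thus a smooth group scheme with $\cG_n(k)=L^j/V^nL^j$, and $\cG_{n+1}\to\cG_n$ is surjective with smooth kernel. We obtain maps, compatible as $n$ varies,
\[ \alpha_n:\cH^j_n\to\cG_n,\qquad\beta_n:\cG_n\to\cH^j_n,\qquad\alpha_n\beta_n=p^a,\quad\beta_n\alpha_n=p^a. \]

Put $Q_n=\cG_n/p^a\cG_n$. The maps $Q_{n+1}\to Q_n$ are surjective with smooth kernels. For large $n$ they are bijective on $k$-points, because $L^j/p^aL^j$ has finite length. So $Q_n$ is a fixed group $Q$ for large $n$. The images of the $\cH^j_n$ in $Q$ form a descending chain of closed subgroup schemes, which becomes a fixed subgroup $\Sigma$ for $n\geq n_0$.

For such $n$, the image $I_n$ of $\alpha_n$ contains $p^a\cG_n$, so it is the preimage of $\Sigma$. As $p^a\cG_n$ is smooth, we get $I_n/(I_n)_{\mathrm{red}}=\Sigma/\Sigma_{\mathrm{red}}$. Choose $m$ such that the $m$-fold relative Frobenius kills this infinitesimal group. The $m$-fold relative Frobenius of $I_n$ then has smooth image. Multiplication by $p^m$ factors through this map, so $p^mI_n$ is smooth. Hence $p^{a+m}\cH^j_n=\beta_n(p^mI_n)$ is smooth. Finally, $p^{n_0}\cH^j_n=0$ for $n<n_0$, and only finitely many $j$ occur.
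\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:imperfect}]
For a finite separable extension $k'/k$, the map $W_n(k)\to W_n(k')$ is finite \'etale, and $W_n\cO_{Z_{k'}}$ is obtained from $W_n\cO_Z$ by base change along it (see \cite[Chapitre 0, 1.5.8]{Ill}). Such an extension kills no classes, so we may assume that $k$ is separably closed.

A smooth commutative group scheme over $k$ then has no higher fppf cohomology (see \cite[Th\'eor\`eme 11.7]{Gro}). By Lemma \ref{lem:smooth}, $p^N$ kills $H^a_{\mathrm{fppf}}(k,\cH^j_n)$ for all $a>0$. By \eqref{eq:fppf} and the hypercohomology spectral sequence, the kernel of $H^i(Z,W_n\cO)\to\cH^i_n(k)$ is bounded. It remains to note that $\cH^i_n(k)\to\cH^i_n(\ol k)$ is injective.
\end{proof}

\section{The theorem for birational morphisms}
\label{sec:birational}

We now prove Theorem \ref{thm:main}. The residue field of $R$ is again arbitrary. The three preceding sections combine to give a statement about regular models that need not be proper.

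\begin{proposition}\label{prop:supports}
Let $Y$ be a regular quasi-projective model. Then the images of the maps
\[ H^i_Z(Y,W_n\cO)\to H^i(Y_0,W_n\cO) \]
form a bounded family, as $i$ and $n$ vary and $Z$ runs over the closed subschemes of $Y_k$ that are proper over $k$.
\end{proposition}
\begin{proof}
Completing $R$ preserves regularity and does not change $Y_0$. Treating the connected components separately, we may therefore assume that $R$ is complete. Let $\ol Y$ be a projective model containing $Y$ as an open subscheme. By de Jong's theorem \cite[Theorem 6.5]{dJ96}, there are a finite extension $R'$ of $R$, with residue field $k'$, and an alteration $f:Y'\to\ol Y$ with $Y'$ projective and strictly semistable over $R'$. Choose a complete discrete valuation ring $R''\supset R'$ with the same uniformiser, whose residue field $k''$ is an algebraic closure of $k'$. Then $Y'_{R''}$ is semistable. None of these choices depends on $Z$ or $n$.

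Let $\tau\in H^i_Z(Y,W_n\cO)$. It is killed by some power of $p$, because $Z\subset Y_0$. As $Z$ is closed in $\ol Y$, excision lets us regard $\tau$ as a class on $\ol Y$. Its pullback is a torsion class $\tau'\in H^i(Y',W_n\cO)$.

By Proposition \ref{prop:semistable}, a fixed power of $p$ kills the image of $\tau'$ on $Y'_{k''}$. By Proposition \ref{prop:imperfect}, the same is true on $Y'_{k'}$, and by Lemma \ref{lem:witt}(1) it is true on $Y'_0$. Restrict to $f^{-1}(Y)$. Since the regular model $Y$ is $+$-rational, Corollary \ref{cor:inj} applies to $f^{-1}(Y)\to Y$ and gives the result.
\end{proof}

A \emph{quasi-resolution} of a model $X$ is a birational morphism $Y'/G\to X$, where $Y'$ is a regular model that is projective over $X$, and $G$ is a finite group acting on $Y'$ over $X$. Quasi-resolutions exist by de Jong's theorem on Galois alterations \cite[Theorem 5.13 and Corollary 5.15]{dJ97}; no inseparable extension occurs, since $K$ has characteristic $0$. By Chow's lemma, every modification of $X$ is dominated by one.

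\begin{theorem}\label{thm:quasi}
If $\pi:Y=Y'/G\to X$ is an admissible quasi-resolution, then the family $\ol C_n(\pi)$ is bounded.
\end{theorem}
\begin{proof}
Write $C_n=C_n(\pi)$ and $\ol C_n=\ol C_n(\pi)$. We argue by induction on $\dim X_K$, for all base rings $R$ at once. We may assume that $X$ is affine, with coordinate ring generated over $R$ by $t_1,\dots,t_m$. We must bound the stalks $\cH^i(\ol C_n)_x$ uniformly in $n$ and $x\in X_0$.

We begin with the non-closed points; there are none if $\dim X_K=0$. The ring $R(t)=R[t]_{(\varpi)}$ is an excellent discrete valuation ring with residue field $k(t)$. Let $X_j$ be the base change of $t_j:X\to\Spec R[t]$ to $R(t)$. If $x\in X_0$ is not closed, then some $t_j$ has transcendental image in the residue field of $x$, and so $x$ lies on $X_j$. In that case $X_j$ is a model over $R(t)$ whose generic fibre has dimension $\dim X_K-1$. It is a localisation of $X$, so $\pi$ restricts to an admissible quasi-resolution of it, and the stalks of $\ol C_n$ are unchanged. There are only finitely many $X_j$. By induction, a single power of $p$ kills $\cH^i(\ol C_n)_x$ for all $i$, all $n$ and all non-closed $x$.

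Now let $x\in X_0$ be closed. In the rest of the proof, boundedness is uniform in both $n$ and $x$. Consider the maps
\begin{equation}\label{eq:chain}
H^i_x(\R\pi_*W_n\cO_Y)\to H^i_x(C_n)\to H^i_x(\ol C_n)\to\cH^i(\ol C_n)_x.
\end{equation}
The first is surjective by Proposition \ref{prop:split}(1). The variety $Y_K$ has quotient singularities, which are rational, so the second has bounded cokernel by Proposition \ref{prop:split}(3). The cokernel of the third embeds in $H^i(U,\ol C_n)$, where $U$ is the punctured spectrum of $\cO_{X_0,x}$. All points of $U$ are non-closed in $X_0$, so this group is bounded by the previous paragraph. Hence the composite \eqref{eq:chain} has bounded cokernel.

It remains to bound the image of \eqref{eq:chain}. The composite factors through
\[ H^i_x(\R\pi_*W_n\cO_Y)=H^i_{\pi^{-1}(x)}(Y,W_n\cO)\to H^i(Y_0,W_n\cO). \]
After pullback to $Y'_0$, this map has bounded image by Proposition \ref{prop:supports}, applied to $Y'$ and its fibre over $x$. By the trace \eqref{eq:trace}, the kernel of $H^i(Y_0,W_n\cO)\to H^i(Y'_0,W_n\cO)$ is killed by $|G|$. This completes the proof.
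\end{proof}

The direct images of $W_n\cO$ do not commute with base change, so passing to fibres needs one more lemma. For a proper morphism $f:Z\to\Spec A$ with $A$ a finite-dimensional noetherian $\F_p$-algebra, let $C_n(f)$ be the cone of $W_n(A)\to\R\Gamma(Z,W_n\cO)$.

\begin{lemma}\label{lem:fibres}
If $C_n(f)$ is bounded, then so is $C_n(f')$, where $f'$ is the base change of $f$ to any quotient of $A$.
\end{lemma}
\begin{proof}
It suffices to treat $A/gA$ for $g\in A$. For an $A$-algebra $B$, consider the sequence
\[ 0\to\bigoplus_{j=0}^{n-2}W_{n-j-1}(B)\xrightarrow{\ \partial\ }\bigoplus_{j=0}^{n-1}W_{n-j}(B)\xrightarrow{\ \epsilon\ }W_n(B)\to W_n(B/gB)\to0. \]
Here $\epsilon((b_j)_j)=\sum_jV^j([g]b_j)$. The map $\partial$ sends an element $b$ of the $j$-th summand to the sum of $Vb$ in the $j$-th summand and $-[g^{p-1}]b$ in the next one. The sequence is natural in $B$, and it is a complex because $[g]Vb=V([g^p]b)$.

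The map $\partial$ is injective since $V$ is. Modulo its image, every element can be written as $([a_0],\dots,[a_{n-1}])$, and $\epsilon$ sends this to the Witt vector $(ga_0,\dots,ga_{n-1})$. So the image of $\epsilon$ is $W_n(gB)$, and $\ker\epsilon/\mathrm{im}\,\partial$ is generated by the elements $[a]$ with $ga=0$, placed in any summand. For such $a$, the element $p[a]=V[a^p]$ is equivalent to $[g^{p-1}a^p]=0$. Hence the homology of the sequence is killed by $p$.

Apply this to $A$ and to $\cO_Z$. Up to a bounded error, $C_n(f')$ is obtained by taking two cones of maps between direct sums of complexes $C_m(f)$ with $m\leq n$. It is therefore bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first check that $\ol C_n(\pi)$ is bounded. In case (b), this follows from Proposition \ref{prop:admissible} and Theorem \ref{thm:quasi}. The same two results cover any quasi-resolution of a $+$-rational model. In case (a), choose $\rho:Y''\to Y$ such that $\pi\rho$ is a quasi-resolution of $X$. Then $\rho$ is a quasi-resolution of $Y$. So $\ol C_n(\pi\rho)$ and $\ol C_n(\rho)$ are bounded, and we conclude from the triangle
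\[ \ol C_n(\pi)\to\ol C_n(\pi\rho)\to\R\pi_*\ol C_n(\rho). \]

The rest of the proof uses only this boundedness and the normality of $X$. Lemma \ref{lem:witt}(1) gives the first assertion of the theorem. By Lemma \ref{lem:fibres}, the groups $H^i(\pi^{-1}(x),W_n\cO)$ are bounded for $i>0$ and $x\in X_k$ closed. If $k$ is perfect, their limit $H^i(\pi^{-1}(x),W\cO)$ is therefore killed by a power of $p$. The fibres are geometrically connected by Zariski's main theorem, so the congruence follows from the result of \cite{BBE} recalled in the introduction.
\end{proof}

\begin{remark}
For $n=1$, Theorem \ref{thm:main} says only that the sheaves $\R^i\pi_*\cO_{Y_k}$ are killed by a power of $p$, which is trivial. Its content is that $N$ does not depend on $n$. We make no claim about the vanishing of $\R^i\pi_*\cO_Y$.
\end{remark}

\section{An application: rational points on proper models}
\label{sec:points}

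On a proper model whose generic fibre has no coherent cohomology in degree $i$, every mixed characteristic Witt class of that degree is torsion. Theorem \ref{thm:global} follows once we know that classes on the special fibre lift.

\begin{proof}[Proof of Theorem \ref{thm:global}]
For (1), choose an alteration $f:Y\to X$ with $Y$ projective and semistable over a finite extension of $R$. By Lemma \ref{lem:witt}(2), there is an exact sequence
\[ H^i(X,W_n\cO)\to H^i(X_0,W_n\cO)\xrightarrow{\ \delta_X\ }H^{i+1}(X,\cO)^{\oplus n}, \]
and a compatible one for $Y$. The image of $\delta_Y$ is bounded, by the first assertion of Proposition \ref{prop:semistable} and Lemma \ref{lem:witt}(1). As $X$ is proper, the only open neighbourhood of $X_0$ is $X$. Proposition \ref{prop:split}(3), applied to a quasi-resolution, thus shows that $X_K$ has rational singularities. It follows that $H^{i+1}(X_K,\cO)\to H^{i+1}(Y_K,\cO)$ is injective, so the kernel of $H^{i+1}(X,\cO)\to H^{i+1}(Y,\cO)$ is killed by a power of $p$. Hence the image of $\delta_X$ is bounded.

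By hypothesis $H^i(X,\cO)$ is torsion, and therefore so is $H^i(X,W_n\cO)$. Its image in $H^i(Y_0,W_n\cO)$ is bounded, by the second assertion of Proposition \ref{prop:semistable} and Lemma \ref{lem:witt}(1). By Corollary \ref{cor:inj}, its image in $H^i(X_0,W_n\cO)$ is bounded as well. So $H^i(X_0,W_n\cO)$ is bounded in degree $i$. The same then holds for $H^i(X_k,W_n\cO)$, and passing to the limit gives (1).

In (2), the fibre $X_k$ is geometrically connected by Zariski's connectedness theorem, and the congruence follows from (1) and \cite{BBE}.

For (3), choose a common quasi-resolution $Y$ of $X$ and $X'$. The proof of Theorem \ref{thm:main} applies to both projections. Summing over their fibres gives $|X(\F_q)|\equiv|Y(\F_q)|\equiv|X'(\F_q)|\bmod q$.
\end{proof}

\section{Two examples from the Fermat cubic}
\label{sec:examples}

Let $E\subset\mathbf{P}^2_{\F_7}$ be the curve $x^3+y^3+z^3=0$. The non-zero cubes in $\F_7$ are $\pm1$, so every rational point of $E$ has a vanishing coordinate, and $|E(\F_7)|=9$. The first example shows that in Theorem \ref{thm:main} it is not enough for $X$ to be normal and Cohen--Macaulay with smooth generic fibre.

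\begin{example}
Let $X=\Spec\Z_7[x,y]/(x^3+y^3+7^3)$. This is a two-dimensional hypersurface that is regular away from the point $(7,x,y)$. The blowup $Y$ of that point has exceptional divisor $E$, so $Y$ is regular. The fibre has $9\not\equiv1\bmod7$ rational points.
\end{example}

The second example shows that the hypotheses concern the total space. The special fibre of a $+$-rational model need not have Witt-rational singularities, so Theorem \ref{thm:main} cannot be obtained by applying a characteristic $p$ statement to $X_k$.

\begin{example}
Let $X=\Spec\Z_7[x,y,z]/(x^3+y^3+z^3-7)$, which is regular. Its special fibre is the cone over $E$, whose resolution has exceptional curve $E$. If $Y$ is the blowup of $X$ at the vertex, then $Y_k$ is the union of that resolution and a projective plane, meeting along $E$. The fibre over the vertex is the plane, and it has $57\equiv1\bmod7$ rational points.
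\end{example}

\end{document}
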